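\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\Cov}{\mathcal{C}}
\newcommand{\Ann}{\mathcal{O}}

\title{The total mass of the Liouville measure on the unit disk\\ and the maximum of the Gaussian Free Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the law of the total mass of the Gaussian multiplicative chaos of the zero boundary Gaussian Free Field on the unit disk, for every $\gamma\in]0,2]$. For $\gamma<2$ we allow an insertion at the origin. The Laplace transform of the mass is the Wronskian of the two decaying solutions of a generalized Mathieu equation. This is a two-dimensional counterpart of the Fyodorov--Bouchaud formula. At $\gamma=2$ it identifies, up to a translation, the limiting law of the maximum of the discrete Gaussian Free Field in a disk. We also give a series for the negative moments in any bounded simply connected domain, when $\gamma^2$ is irrational.
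\end{abstract}

\noindent{\bf Key words or phrases:} Liouville Quantum Gravity, Gaussian multiplicative chaos, extremes of the Gaussian Free Field, Ward identities, Jack polynomials, Mathieu equation.

\tableofcontents

\section{Introduction}

Our question is most easily explained in dimension one. Let $B$ be a Brownian motion and $\gamma,a>0$. The law of
\begin{equation}\label{dufresne}
\int_0^\infty e^{\gamma(B_r-ar)}\,dr
\end{equation}
can be computed. By the Feynman--Kac formula, its Laplace transform is given by the decaying solution of a Schr\"odinger equation whose potential is an exponential wall. One finds a multiple of the inverse of a Gamma variable \cite{Duf}.

Now replace Brownian motion by the Gaussian Free Field (GFF) $X$ on the unit disk $\D$ with zero boundary values. For $\gamma\in]0,2[$, Kahane's Gaussian multiplicative chaos (GMC) \cite{Kah,DS} defines the Liouville measure
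\[
M(dz)=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma X_\epsilon(z)}\,d^2z,
\]
where $X_\epsilon$ is the circle average. Put $Q=\frac2\gamma+\frac\gamma2$. For $\alpha<Q$, the analogue of \eqref{dufresne} is
\begin{equation}\label{defZ}
Z=\int_\D|z|^{-\alpha\gamma}M(dz).
\end{equation}
For $\alpha=0$ this is the quantum area of the disk. The Markov process behind it, the restriction of $X$ to shrinking circles, is infinite dimensional, so there is no evident reason for an ordinary differential equation to govern the law of $Z$.

We prove that one does. It has two exponential walls instead of one. Set
\begin{equation}\label{param}
\beta=\frac{\gamma^2}4,\qquad \nu=\frac\gamma2(Q-\alpha),\qquad \sigma=\frac{\pi\Gamma(\beta)}{\Gamma(1-\beta)},
\end{equation}
and consider the generalized Mathieu equation
\begin{equation}\label{ODE}
y''(x)=\Big(\frac{\nu^2}4+e^{-x}+\beta^2t\,e^{\beta x}\Big)y(x),\qquad x\in\R .
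\end{equation}
Let $y_-,y_+$ be the solutions with $y_-\sim\sqrt\pi\,e^{x/4}\exp(-2e^{-x/2})$ at $-\infty$ and $y_+\sim\sqrt\pi\,(te^{\beta x})^{-1/4}\exp(-2\sqrt t\,e^{\beta x/2})$ at $+\infty$. Our main result, Theorem~\ref{th:main}, is that for all $t>0$
\begin{equation}\label{mainformula}
\E\big[e^{-tZ/\sigma}\big]=\frac{t^{\nu/(2\beta)}}{\Gamma(1+\nu)\Gamma(\nu/\beta)}\,\big(y_+y_-'-y_+'y_-\big).
\end{equation}

The formula has a limit as $\gamma\to2$, which is of independent interest. The centered maximum of the two-dimensional discrete GFF converges in law \cite{BDZ}, and the limit is a Gumbel variable shifted by the logarithm of the total mass of critical GMC \cite{BL}. As far as we know, this law had not been computed for any domain. We show in Theorem~\ref{th:max} that in a disk its distribution function is
\[
x\longmapsto -t\,Y_t(0)\,Y_t'(0),\qquad t=c_*e^{-\sqrt{2\pi}\,x},
\]
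where $Y_t$ is the normalized decaying solution of the modified Mathieu equation $Y''(r)=(1+2\sqrt t\cosh r)Y(r)$. The constant $c_*$ only translates the law, and we do not compute it.

\subsection{On the difference with earlier exact formulas}

\subsubsection*{Chaos in dimension one}
Fyodorov and Bouchaud \cite{FB} predicted the law of the total mass of GMC on the circle, and with it the law of the maximum of the underlying field. Their formula for the mass was proved by Remy \cite{Remy}, and again by Chhaibi and Najnudel \cite{CN}. The formula on an interval, predicted in \cite{FLR,Ost}, was proved by Remy and Zhu \cite{RZ}.

\subsubsection*{Chaos in dimension two}
Liouville Quantum Field Theory was constructed on the sphere by David, Kupiainen, Rhodes and Vargas \cite{DKRV}, and on the disk by Huang, Rhodes and Vargas \cite{HRV}. Its correlation functions are moments of total masses of GMC. The structure constants have since been computed \cite{KRV,ARS,ARSZ}, and the conformal bootstrap has been established on the sphere \cite{GKRV} and, for $\gamma<\sqrt2$, on surfaces with boundary \cite{GRW}.

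These results do not give the law of a variable like $Z$. Conformal invariance ties the order of the moment to the weights of the insertions, so one obtains a single moment of each bulk mass. The Gamma law of the volume in \cite[Section~3.6]{HRV} is of another nature: it holds under the Liouville probability measure and comes from the zero mode. For $Z$ itself, the upper tail was known \cite{RVtail,Wong}.

The Laplace transform of $Z$, viewed as a function of the boundary values of the field, is up to a simple factor the eigenstate $\Psi_\alpha$ of the Liouville Hamiltonian \cite{GKRV}. Thus \eqref{mainformula} evaluates this eigenstate on constant fields. Theorem~\ref{th:general} treats general boundary values.

\subsubsection*{Origin of the differential equation}
Equation \eqref{ODE} was studied by Al.~Zamolodchikov \cite{Zam}, following the discovery by Dorey--Tateo \cite{DT} and Bazhanov--Lukyanov--Zamolodchikov \cite{BLZ} that spectral determinants occur in integrable field theory. Our proof goes through a sum over partitions. For negative $\beta$, sums of this type were found by Fendley, Lesage and Saleur \cite{FLS} for a Coulomb gas on the circle, and Cao and Le~Doussal \cite{CL} used them to predict the joint law of the maximum and the minimum of a field on the circle. The quantum B\"acklund transformation of \cite{BCT} is a heuristic reason to expect such sums in dimension two. None of these works is used in our proofs.

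\subsubsection*{Outline of the proof}
We first add to $X$ an independent harmonic function whose covariance is one quarter of what would produce the Neumann GFF of \cite{HRV}. The resulting chaos satisfies two special Ward identities, which show that its Wiener chaos expansion is diagonal in the basis of Jack polynomials. Its total mass is then a product of powers of three independent Gamma variables. This auxiliary field is one component of an $\mathfrak{sl}_3$ Toda field with a twisted boundary condition, and its moments have the form of the one-point functions predicted by Fateev and Ribault \cite{FR}. We next remove the harmonic function with Mehler's formula, which yields a sum of positive terms indexed by partitions. Finally we recognize this sum as the Mellin transform of the right-hand side of \eqref{mainformula}.

\section{Background and preliminary results}

Until Section~\ref{sec:crit}, $\gamma\in]0,2[$ and $\alpha<Q$, so that $0<\beta<1$ and $\nu>0$. Note that $\alpha\gamma=2(1+\beta-\nu)<4$. The letter $C$ denotes a finite positive constant that may change from line to line, and $m(f)$ stands for $\int f\,dm$.

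\subsection{Two Gaussian fields and their chaos}

The field $X$ has covariance $\ln\frac{|1-z\bar w|}{|z-w|}$, and $M$ has intensity $(1-|z|^2)^{2\beta}d^2z$. Let $(\xi_n)_{n\ge1}$ be independent standard complex Gaussian variables, with $\E|\xi_n|^2=1$, independent of $X$. Set
\begin{equation}\label{defm}
\varphi(z)=\sum_{n\ge1}\sqrt{\beta/n}\;\xi_nz^n,\qquad \m(dz)=|e^{\varphi(z)}|^2|z|^{-\alpha\gamma}M(dz),\qquad A=\m(\D).
\end{equation}
The field $\Phi=\gamma X+2\operatorname{Re}\varphi$ has covariance
\[
\Cov(z,w)=-4\beta\ln|z-w|+2\beta\ln|1-z\bar w|.
\]
If $M_\Phi=e^{\Phi-\frac12\E\Phi^2}d^2z$ is its normalized chaos, then
\[
\m=\omega\,M_\Phi,\qquad \omega(z)=|z|^{-\alpha\gamma}(1-|z|^2)^\beta .
\]
We use Kahane's convexity inequality and the following standard facts \cite{RV,DKRV,JSW}.
\begin{enumerate}
\item[(a)] The chaos measures have no atoms. The mass of a ball compactly contained in $\D$ has finite moments of every order $p\in]-\infty,1/\beta[$, uniformly along mollifications of the field.
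\item[(b)] The variable $\int_{|z|<1/2}|z|^{-\alpha\gamma}M(dz)$ has finite moments of order $p<\min(1,\nu)/\beta$. In particular $Z$ and $A$ are finite.
\item[(c)] (Girsanov) Put $\m^z=e^{\Cov(z,\cdot)}\m$. Then $\E\int F(z,\m)\,\m(dz)=\int\E[F(z,\m^z)]\,\omega(z)\,d^2z$ for $F\ge0$.
\item[(d)] For $f$ continuous with compact support in $\D$, $M(f)$ is continuous in probability in $\gamma$.
\end{enumerate}
For fixed $\alpha$, the variables $Z$ and $A$ are also continuous in probability in $\gamma$. Indeed, the mass near $\partial\D$ is controlled by its mean. Near the origin, conditioning on $X_r(0)$ and using Jensen's inequality gives
\[
\E\Big[\Big(\int_{r/2<|z|\le r}|z|^{-\alpha\gamma}M(dz)\Big)^p\Big]\le Cr^{2\nu p-2\beta p^2}\qquad(0<p\le1,\ r\le1/2),
\]
locally uniformly in $\gamma$. For small $p$ we can sum this over dyadic $r$.

Let $\Ann=\{1/4\le|w|\le1/3\}$. Then
\begin{equation}\label{lower}
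e^{\Cov(z,w)}\ge C^{-1}\qquad\text{for }z\in\overline\D,\ w\in\Ann .
\end{equation}
Since $\m(\Ann)$ has all negative moments, this will dominate the negative powers that occur below.

\subsection{An insertion close to the boundary}

\begin{lemma}\label{whitney}
Let $3/4\le|z|<1$, $d=1-|z|$ and $B_z=B(z,d/2)$. The following bounds hold uniformly in $z$.
\begin{enumerate}
\item If $|w|\ge1/2$ and $w\notin B_z$, then $e^{\Cov(z,w)}\omega(w)\le C|1-z\bar w|^{-\beta}\le C|z-w|^{-\beta}$.
\item If $0<p<\min(1,1/\beta-1)$, then $\E[\m^z(B_z)^p]\le Cd^{(2-\beta)p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside $B_z$ we have $|z-w|\le|1-z\bar w|\le2d+|z-w|\le5|z-w|$. Also $1-|w|\le|1-z\bar w|$. This gives the first claim.

For $w,w'\in B_z$, the quantity $|1-w\bar w'|$ is comparable to $d$. After the change of variables $w=z+d\zeta$,
\[
\m^z(B_z)\le Cd^{2-\beta}\int_{|\zeta|<1/2}|\zeta|^{-\gamma^2}\widetilde M(d\zeta),
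\]
where $\widetilde M$ is the normalized chaos of $\Phi(z+d\,\cdot)$. The covariance of this field is $-4\beta\ln|\zeta-\zeta'|+2\beta\ln(1/d)+O(1)$, so it is at least that of $\gamma X$ minus a constant. Apply Kahane's inequality to the concave function $x^p$, and then (b) with $\alpha=\gamma$, for which $\nu=1-\beta$.
\end{proof}

\subsection{Jack polynomials}\label{sec:jack}

Put $\theta=-\beta$ and $\rho=1+\beta=1-\theta$. Let $\Lambda=\C[p_1,p_2,\dots]$ with $\deg p_k=k$. We equip $\Lambda$ with the nondegenerate symmetric bilinear form for which $(1,1)=1$ and the adjoint of multiplication by $p_k$ is
\[
p_k^*=\frac k\theta\frac\partial{\partial p_k}.
\]
The box $\square$ in row $i$ and column $j$ of a partition has content
\[
c_\square=(j-1)+\beta(i-1).
\]
The Calogero--Sutherland operator is the self-adjoint operator
\[
\mathsf H=\frac{\theta^2}2\sum_{k,l\ge1}\big(p_{k+l}p_k^*p_l^*+p_kp_lp_{k+l}^*\big)+\frac{\theta\rho}2\sum_{k\ge1}(k-1)p_kp_k^* .
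\]
For irrational $\beta$, the Jack polynomials $P_\lambda$ with parameter $1/\theta$ have the following properties; see \cite{Sta}, \cite[Chapter~VI.10]{Mac} and \cite{AMOS}.
\begin{enumerate}
\item[(J1)] They form an orthogonal basis of $\Lambda$, and $\mathsf HP_\lambda=\big(\sum_{\square\in\lambda}c_\square\big)P_\lambda$.
\item[(J2)] We have $p_1P_\mu=\sum_\lambda\psi_{\lambda/\mu}P_\lambda$, where $\lambda$ runs over the partitions obtained by adding a box to $\mu$, and all $\psi_{\lambda/\mu}\ne0$.
\item[(J3)] The coefficient $g_k$ of $x^k$ in $\exp(\theta\sum_np_nx^n/n)$ is a multiple of the one-row polynomial $P_{(k)}$.
\end{enumerate}
These are identities between rational functions of $\theta$. The poles of the $P_\lambda$, and the zeros and poles of their norms and of the $\psi_{\lambda/\mu}$, are at rational $\theta$. So the negative sign of $\theta$ causes no difficulty.

\begin{lemma}\label{pieri}
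For $u_1,u_2\in\C$, the operator
\[
E(u_1,u_2)=\theta\sum_{k,l\ge1}\big(p_{k+l+1}p_k^*p_l^*+p_kp_lp_{k+l-1}^*\big)+\sum_{k\ge1}(\rho k+u_1+u_2)p_{k+1}p_k^*+\frac{u_1u_2}\theta p_1
\]
satisfies $E(u_1,u_2)P_\mu=\theta^{-1}\sum_{\lambda=\mu\cup\square}(u_1+c_\square)(u_2+c_\square)\psi_{\lambda/\mu}P_\lambda$.
\end{lemma}

\begin{proof}
Let $e=[\mathsf H,p_1]=\theta\sum_kp_{k+1}p_k^*$. Then $[e,p_k]=kp_{k+1}$ and $[e,p_k^*]=-kp_{k-1}^*$, with $p_0^*=0$. Hence
\[
[\mathsf H,e]=\theta^2\sum_{k,l\ge1}\big(p_{k+l+1}p_k^*p_l^*+p_kp_lp_{k+l-1}^*\big)+\theta\rho\sum_{k\ge1}k\,p_{k+1}p_k^* .
\]
So $\theta E(u_1,u_2)=[\mathsf H,[\mathsf H,p_1]]+(u_1+u_2)[\mathsf H,p_1]+u_1u_2p_1$, and we apply (J1) and (J2).
\end{proof}

We write $\bar\Lambda=\C[\bar p_1,\bar p_2,\dots]$ for a second copy of $\Lambda$. A bar over a polynomial or an operator exchanges the letters $p$ and $\bar p$, and leaves the coefficients unchanged.

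\subsection{The generalized Mathieu equation}\label{sec:ode}

In this subsection $\beta,\nu,t$ are arbitrary positive numbers. The Bessel functions
\[
k_-(x)=2K_\nu(2e^{-x/2}),\qquad k_+(x)=2K_{\nu/\beta}(2\sqrt t\,e^{\beta x/2})
\]
solve \eqref{ODE} with, respectively, the right and the left wall removed. They have the asymptotics required of $y_-$ and $y_+$. Set $y_0=k_-$ and
\[
y_n(x)=k_-(x)\int_{-\infty}^x\frac1{k_-(x')^2}\int_{-\infty}^{x'}\beta^2e^{\beta x''}k_-(x'')\,y_{n-1}(x'')\,dx''\,dx' .
\]
Since $k_-$ is increasing, induction gives
\begin{equation}\label{yn}
0<y_n\le\frac{e^{n\beta x}}{n!^2}\,k_-,\qquad y_n''=\Big(\frac{\nu^2}4+e^{-x}\Big)y_n+\beta^2e^{\beta x}y_{n-1}\qquad(n\ge1).
\end{equation}
Thus $y_-=\sum_nt^ny_n$ solves \eqref{ODE} and $y_-\sim k_-$ at $-\infty$. It is the only such solution, because the potential is positive. The change of variable $x\mapsto-\beta x-\ln t$ turns \eqref{ODE} into the same equation with parameters $(1/\beta,\nu/\beta,t^{1/\beta})$, and this produces $y_+$. We define
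\[
W_{\beta,\nu}(t)=\frac{t^{\nu/(2\beta)}}{\Gamma(1+\nu)\Gamma(\nu/\beta)}\,\big(y_+y_-'-y_+'y_-\big).
\]
The series show that $W$ is continuous in $(\beta,\nu,t)$. For $s>0$ and a partition $\lambda$, put
\begin{align}
N(s)&=\frac{\Gamma(s+\nu/\beta)\,\Gamma(1+\beta s)\,\Gamma(1+\nu+\beta s)}{\Gamma(\nu/\beta)\,\Gamma(1+\nu)},\label{defN}\\
d_\lambda(s)&=\prod_{\square\in\lambda}\frac{(\beta s+c_\square)(\beta s+\nu+c_\square)}{(\beta s+c_\square+1+\beta)(\beta s+\nu+c_\square+1+\beta)} .\label{defd}
\end{align}

\begin{proposition}[Mellin transform of the Wronskian]\label{mellin}
For $s>0$, as an identity in $]0,\infty]$,
\[
\int_0^\infty t^{s-1}W_{\beta,\nu}(t)\,dt=\Gamma(s)N(s)\sum_\lambda d_\lambda(s),
\]
where the sum is over all partitions, including the empty one.
\end{proposition}

\begin{proof}
The function $k_+y_-'-k_+'y_-$ has derivative $e^{-x}k_+y_-$ and tends to $0$ at $-\infty$. Its two terms are positive. At $+\infty$ we have $y_+\sim k_+$ and, by integrating the equations, $y_+'\sim k_+'$. Therefore
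\begin{equation}\label{wronsk}
y_+y_-'-y_+'y_-=\int_\R e^{-x}k_+y_-\,dx=\sum_{n\ge0}t^n\int_\R e^{-x}k_+y_n\,dx .
\end{equation}
Write $\hat y_n(\zeta)=\int e^{-\zeta x}y_n\,dx$, which is finite for $\zeta>n\beta+\nu/2$. Put $\Gamma_\nu(\zeta)=\Gamma(\zeta+\nu/2)\Gamma(\zeta-\nu/2)$ and $\zeta_0=\beta s+\nu/2$. The classical formula $\int_0^\infty v^{\zeta-1}2K_\nu(2\sqrt v)\,dv=\Gamma_\nu(\zeta)$ gives $\hat y_0=\Gamma_\nu$. With \eqref{wronsk} and Tonelli's theorem, it also gives
\begin{equation}\label{tonelli}
\Gamma(1+\nu)\Gamma(\nu/\beta)\int_0^\infty t^{s-1}W_{\beta,\nu}(t)\,dt=\sum_{n\ge0}\Gamma(s+n)\Gamma(s+n+\nu/\beta)\,\hat y_n(\zeta_0+1+n\beta).
\end{equation}
The equation in \eqref{yn} becomes $(\zeta^2-\nu^2/4)\hat y_n(\zeta)=\hat y_n(\zeta+1)+\beta^2\hat y_{n-1}(\zeta-\beta)$. For $r_n=\hat y_n/\Gamma_\nu$, this reads
\[
r_n(\zeta)=r_n(\zeta+1)+\beta^2\,\frac{\Gamma_\nu(\zeta-\beta)}{\Gamma_\nu(\zeta+1)}\,r_{n-1}(\zeta-\beta).
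\]
For $n\ge1$, the bound in \eqref{yn} gives $r_n(\zeta)\le\Gamma_\nu(\zeta-n\beta)/\Gamma_\nu(\zeta)$, which tends to $0$ as $\zeta\to\infty$. Summing the recursion and iterating down to $r_0=1$, we get
\[
r_n(\zeta_0+1+n\beta)=\beta^{2n}\sum_{\lambda_1\ge\dots\ge\lambda_n\ge1}\ \prod_{i=1}^n\frac{\Gamma_\nu(\zeta_0+\lambda_i+(i-1)\beta)}{\Gamma_\nu(\zeta_0+\lambda_i+1+i\beta)} .
\]
Taking the product \eqref{defd} row by row, we see that $d_\lambda(s)$ equals the product in the last display multiplied by
\[
\prod_{i=1}^n\frac{\Gamma_\nu(\zeta_0+1+i\beta)}{\Gamma_\nu(\zeta_0+(i-1)\beta)}=\beta^{2n}\,\frac{\Gamma_\nu(\zeta_0+1+n\beta)}{\Gamma_\nu(\zeta_0+1)}\,\frac{\Gamma(s+n)\Gamma(s+n+\nu/\beta)}{\Gamma(s)\Gamma(s+\nu/\beta)} .
\]
So the $n$-th term of \eqref{tonelli} is $\Gamma(s)\Gamma(s+\nu/\beta)\Gamma_\nu(\zeta_0+1)$ times the sum of $d_\lambda(s)$ over the partitions with exactly $n$ rows.
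\end{proof}

\section{The law of the total mass}

\subsection{Statement of the results}

\begin{theorem}[Total mass of the Liouville measure]\label{th:main}
Let $\gamma\in]0,2[$ and $\alpha<Q$. For all $t,s>0$,
\[
\E\big[e^{-tZ/\sigma}\big]=W_{\beta,\nu}(t),\qquad \E\big[(Z/\sigma)^{-s}\big]=N(s)\sum_\lambda d_\lambda(s).
\]
\end{theorem}

The term of the empty partition corresponds to the auxiliary mass $A$ of \eqref{defm}.

\begin{theorem}[The auxiliary chaos]\label{th:aux}
Let $\gamma\in]0,2[$ and $\alpha<Q$. Then $\E[(A/\sigma)^{-s}]=N(s)$ for $s>0$. Equivalently,
\[
A\overset{\rm law}=\sigma\;\mathcal G_{\nu/\beta}^{-1}\;\mathcal G_1^{-\beta}\;\mathcal G_{1+\nu}^{-\beta},
\]
where the three factors are independent and $\mathcal G_a$ has density $x^{a-1}e^{-x}/\Gamma(a)$.
\end{theorem}

To treat other boundary values, let $\phi(z)=\sum_{n\ge1}t_nz^n$ be holomorphic in $\D$, with
\begin{equation}\label{condphi}
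\int_\D|e^{\phi(z)}|^2(1-|z|^2)^{2\beta}\,d^2z<\infty,
\end{equation}
and put $Z(\phi)=\int_\D|e^{\phi}|^2|z|^{-\alpha\gamma}dM$. For irrational $\beta$, define $a_{\lambda\mu}(\phi)$ by the identity of formal series
\begin{equation}\label{defa}
\exp\sum_{n\ge1}\Big(t_np_n+\bar t_n\bar p_n-\frac\beta np_n\bar p_n\Big)=\sum_{\lambda,\mu}a_{\lambda\mu}(\phi)\,\frac{P_\lambda\bar P_\mu}{(P_\lambda,P_\lambda)},
\end{equation}
where $\bar t_n$ is the complex conjugate of $t_n$. For $\phi=0$ the left-hand side is the reproducing kernel of the bilinear form, so $a_{\lambda\mu}(0)=\delta_{\lambda\mu}$.

\begin{theorem}[General boundary values]\label{th:general}
Assume that $\gamma^2$ is irrational and that \eqref{condphi} holds. For $s>0$,
\[
\E\big[(Z(\phi)/\sigma)^{-s}\big]=N(s)\,\lim_{q\uparrow1}\sum_{k\ge0}q^k\sum_{|\lambda|=k}a_{\lambda\lambda}(\phi)\,d_\lambda(s).
\]
\end{theorem}

This covers every bounded simply connected domain $D=\psi(\D)$, with $\psi$ conformal. By the change of coordinates formula \cite{DS}, the Liouville mass of $D$ has the law of $|\psi'(0)|^{\gamma Q}Z(\phi)$, with $\alpha=0$ and $\phi=(1+\beta)\log(\psi'/\psi'(0))$. Condition \eqref{condphi} holds because $(1-|z|^2)|\psi'|$ is bounded and $|\psi'|^2$ is integrable.

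\begin{remark}
The change of variable in Section~\ref{sec:ode} gives $W_{\beta,\nu}(t)=W_{1/\beta,\nu/\beta}(t^{1/\beta})$. This is the duality $\gamma\leftrightarrow4/\gamma$, observed in dimension one in \cite{FLR}. As a check on the constants, set $s=-1$ in Theorem~\ref{th:main}, with $\nu>\beta$. Only partitions with at most one row contribute. Gauss's summation then gives $\pi\Gamma(\nu-\beta)\Gamma(1+2\beta)/\Gamma(1+\nu+\beta)$, which is indeed $\E[Z]$.
\end{remark}

The rest of this section proves the three theorems. We fix $s>0$ and write
\[
u_1=\beta s,\qquad u_2=\beta s+\nu,\qquad U=u_1+u_2 .
\]
Until Section~\ref{sec:end} we assume that $\beta$ is irrational.

\subsection{Ward identities}

If $-s$ were a positive integer, $\E[A^{-s}]$ would be an integral over $-s$ points $z_i$, into which we could insert the power sums $p_n=\sum z_i^n$ and $\bar p_n=\sum\bar z_i^n$. We now define such insertions for $s>0$.

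Let $h=\sum_n(\tau_nz^n+\tau_n'\bar z^n)$ be a finite sum with small complex coefficients, so that $|h|\le1$ on $\D$. Let $\mathsf e_h=\exp\sum_n(\tau_np_n+\tau_n'\bar p_n)$. For a function $a(z)$ and a kernel $\kappa(z,w)$, set
\begin{align*}
\langle\mathsf e_h\rangle&=\E\big[\m(e^h)^{-s}\big],\\
\langle\p(a)\,\mathsf e_h\rangle&=-s\,\E\big[\m(e^h)^{-s-1}\m(ae^h)\big],\\
\langle\p_2(\kappa)\,\mathsf e_h\rangle&=s(s+1)\,\E\Big[\m(e^h)^{-s-2}\iint\kappa(z,w)e^{h(z)+h(w)}\m(dz)\m(dw)\Big].
\end{align*}
Taking Taylor coefficients in $(\tau,\tau')$ defines $\langle F\rangle$, $\langle\p(a)F\rangle$ and $\langle\p_2(\kappa)F\rangle$ for $F\in\Lambda\otimes\bar\Lambda$. The symbols $\p(a)$ and $\p_2(\kappa)$ play the roles of $\sum_ia(z_i)$ and $\sum_{i\ne j}\kappa(z_i,z_j)$. The definitions and their derivatives in $(\tau,\tau')$ show that, inside brackets,
\begin{equation}\label{rules}
\p(z^n)=p_n,\quad\p(\bar z^n)=\bar p_n,\quad\p(1)=-s,\quad\p(a)\p(b)=\p(ab)+\p_2(a\otimes b)
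\end{equation}
for $n\ge1$ and $b\in\{1,z^n,\bar z^n\}$. Moreover
\begin{equation}\label{bounds}
|\langle\p(a)F\rangle|\le C_F\,\E\big[A^{-s-1}\m(|a|)\big],\qquad|\langle\p_2(\kappa)F\rangle|\le C_F\,\E\Big[A^{-s-2}\iint|\kappa|\,d\m\,d\m\Big].
\end{equation}

We also need a cutoff. For $\epsilon<1/8$, choose a smooth radial function $\chi_\epsilon:\D\to[0,1]$ with gradient $O(1/\epsilon)$, equal to $1$ for $\epsilon\le|z|\le1-2\epsilon$ and to $0$ for $|z|\ge1-\epsilon$. For $|z|\le\epsilon$ we take $\chi_\epsilon(z)=\chi(|z|/\epsilon)$, where $\chi$ is fixed, positive on $]0,1]$, and equal to $r^6$ near $0$. Then $\chi_\epsilon\omega$ is of class $C^1$. Put
\[
\m_\epsilon=\chi_\epsilon\m,\qquad A_\epsilon=\m_\epsilon(\D),\qquad\eta=z\partial_z\chi_\epsilon/\chi_\epsilon,
\]
with $\eta=0$ where $\chi_\epsilon=0$. The function $\eta$ is real, and it is bounded on $\{|z|\le\epsilon\}$ uniformly in $\epsilon$.

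Let $\langle\cdot\rangle_\epsilon$ be the bracket defined with $\m_\epsilon$ in place of $\m$. By dominated convergence, $\langle F\rangle_\epsilon\to\langle F\rangle$ for each $F\in\Lambda\otimes\bar\Lambda$. For fixed $\epsilon$, the bracket of a monomial with a given number of factors decays exponentially in its degree. So all the series below converge absolutely inside $\langle\cdot\rangle_\epsilon$. Define
\begin{align*}
L_0&=\theta\sum_{l\ge1}p_l(p_l^*+\bar p_l)+\frac{u_1u_2}\theta,\\
L_k&=\theta\sum_{l\ge1}p_{k+l}(p_l^*+\bar p_l)+(\rho k+U)p_k+\theta\sum_{j=1}^{k-1}p_jp_{k-j}\qquad(k\ge1).
\end{align*}

\begin{lemma}\label{ward}
For $k\ge0$ and $F\in\Lambda\otimes\bar\Lambda$,
\[
\langle L_kF\rangle_\epsilon=-\langle\p(z^k\eta)F\rangle_\epsilon,\qquad\langle\bar L_kF\rangle_\epsilon=-\langle\p(\bar z^k\eta)F\rangle_\epsilon .
\]
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first identity. Let $g=\chi_\epsilon\omega e^h$. Convolve $\Phi$ with a smooth nonnegative radial mollifier supported in $B(0,\delta)$, and call $\Cov_\delta$ and $M_\delta$ the resulting covariance and normalized chaos. On the support of $g$, for small $\delta$,
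\[
\partial_z\Cov_\delta(z,w)=-2\beta\,\frac{\vartheta(|z-w|/\delta)}{z-w}-\beta\,\frac{\bar w}{1-z\bar w},
\]
where $0\le\vartheta\le1$ and $\vartheta=1$ on $[2,\infty[$. We start from
\[
\int_\D\partial_z\Big(z^{k+1}g(z)\,\E\big[-s\,M_\delta\big(ge^{\Cov_\delta(z,\cdot)}\big)^{-s-1}\big]\Big)d^2z=0 .
\]
Expand the derivative, undo the Girsanov shift, and symmetrize the first term of $\partial_z\Cov_\delta$ in $(z,w)$. This gives
\begin{multline*}
-s\,\E\big[M_\delta(g)^{-s-1}M_\delta\big(\partial_z(z^{k+1}g)\big)\big]\\
+s(s+1)\,\E\Big[M_\delta(g)^{-s-2}\iint\kappa_\delta(z,w)g(z)g(w)M_\delta(dz)M_\delta(dw)\Big]=0 .
\end{multline*}
The kernels $\kappa_\delta$ are uniformly bounded. For $|z-w|\ge2\delta$ they coincide with
\[
\kappa(z,w)=-\beta\sum_{j=0}^kz^jw^{k-j}-\beta\sum_{l\ge1}z^{k+l}\bar w^l .
\]
As $M_\Phi$ has no atoms, both random variables converge in probability when $\delta\to0$. They are uniformly integrable by (a) and H\"older's inequality. The limit is
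\[
\Big\langle\Big(\p\big(\partial_z(z^{k+1}g)/g\big)+\p_2(\kappa)\Big)\mathsf e_h\Big\rangle_\epsilon=0 .
\]
Now
\[
\partial_z(z^{k+1}g)/g=(k+\nu-\beta)z^k+z^k\eta+\sum_ll\tau_lz^{k+l}-\beta\sum_{l\ge1}z^{k+l}\bar z^l .
\]
By \eqref{rules}, with $p_0=-s$, the factor in front of $\mathsf e_h$ is therefore
\[
\p(z^k\eta)+(\rho k+\nu)p_k+\theta\sum_{j=0}^kp_jp_{k-j}+\sum_{l\ge1}p_{k+l}(l\tau_l+\theta\bar p_l).
\]
Since $l\tau_l\mathsf e_h=\theta p_l^*\mathsf e_h$, this is the claim for the generating function $\mathsf e_h$.
\end{proof}

The next estimate will remove the cutoff. It is the only delicate point when $\gamma$ is close to $2$.

\begin{lemma}\label{error}
As $\epsilon\to0$,
\[
R_\epsilon:=\E\Big[A_\epsilon^{-s-2}\iint\frac{|\eta(z)|}{|1-z\bar w|}\,\m_\epsilon(dz)\m_\epsilon(dw)\Big]\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
The region $|z|\le\epsilon$ contributes at most $C\,\E[A_\epsilon^{-s-1}\m_\epsilon(B(0,\epsilon))]$. This tends to $0$ by dominated convergence.

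In the region $1-2\epsilon\le|z|\le1-\epsilon$, the integral of $|\eta|\chi_\epsilon\omega$ is at most $C\epsilon^\beta$. Put $\m^z_\epsilon=\chi_\epsilon\m^z$ and $A^z=\m_\epsilon^z(\D)$. By (c), this region contributes at most
\[
C\epsilon^\beta\sup_z\,\E\Big[(A^z)^{-s-2}\int\frac{\m^z_\epsilon(dw)}{|1-z\bar w|}\Big].
\]
We split the integral in $w$ into three parts, and use $A^z\ge C^{-1}\m(\Ann)$ throughout.

The part $|w|\le1/2$ gives an expectation at most $C\,\E[(A^z)^{-s-1}]\le C$.

On $\{|w|>1/2\}\setminus B_z$ we apply (c) once more. By \eqref{lower} and Lemma~\ref{whitney}, the expectation is at most $C\int_\D|z-w|^{-1-\beta}d^2w\le C$.

On $B_z$ we use $|1-z\bar w|\ge\epsilon$ and $\m_\epsilon^z(B_z)\le(A^z)^\beta\,\m^z(B_z)^{1-\beta}$. Choose $p$ with $1-\beta<p<\min(1,1/\beta-1)$. H\"older's inequality and Lemma~\ref{whitney} bound the expectation by $C\epsilon^{-1+(2-\beta)(1-\beta)}$.

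Altogether the boundary region contributes $O(\epsilon^\beta+\epsilon^{(1-\beta)^2})$.
\end{proof}

\subsection{Orthogonality of the Jack polynomials}

\begin{proposition}\label{orth}
For all partitions $\lambda,\mu$,
\[
\langle P_\lambda\bar P_\mu\rangle=\delta_{\lambda\mu}\,(P_\lambda,P_\lambda)\,d_\lambda(s)\,\E[A^{-s}].
\]
\end{proposition}

\begin{proof}
We form two combinations of the $L_k$ and $\bar L_k$ in which all infinite sums of multiplication operators cancel. The first is modelled on the expression of $\mathsf H$ through Virasoro generators in \cite{AMOS}.

\emph{Step 1: two operator identities.} Let $\mathsf N=\theta\sum p_kp_k^*$ be the degree operator, and set $H=\theta^{-1}(2\mathsf H+(\rho+U)\mathsf N)$. Define the multiplication operators
\begin{align*}
T_1&=\theta\sum_{k,l\ge1}(p_{k+l}\bar p_k\bar p_l+p_kp_l\bar p_{k+l})+\sum_{k\ge1}(\rho k+U)p_k\bar p_k,\\
T_2&=\theta\sum_{k,l\ge1}(p_{k+l-1}\bar p_k\bar p_l+p_kp_l\bar p_{k+l+1})+\sum_{k\ge1}(\rho k+U)p_k\bar p_{k+1}+\frac{u_1u_2}\theta\bar p_1 .
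\end{align*}
The symmetrization of $(p_l^*+\bar p_l)(p_k^*-\bar p_k)$ in $(k,l)$ is $p_k^*p_l^*-\bar p_k\bar p_l$. Substituting the definition of $L_k$ therefore gives
\begin{align}
\sum_{k\ge1}L_k(p_k^*-\bar p_k)&=H-T_1,\label{id1}\\
\sum_{k\ge1}L_{k-1}(p_k^*-\bar p_k)&=E(u_1,u_2)^*-T_2,\label{id2}\\
\sum_{k\ge1}\bar L_{k+1}(\bar p_k^*-p_k)+\frac\rho\theta\bar L_1&=\bar E(u_1+\rho,u_2+\rho)-T_2 .\label{id3}
\end{align}
In \eqref{id3}, the coefficient of $\bar p_{k+1}\bar p_k^*$ is $\rho(k+1)+U+\rho$, and that of $p_k\bar p_{k+1}$ is $-\rho(k+1)-U+\rho$. For the coefficient of $\bar p_1$ we used $\rho(\rho+U)=(u_1+\rho)(u_2+\rho)-u_1u_2$.

Since $\bar T_1=T_1$, subtracting from \eqref{id1} its barred version leaves $S_1=H-\bar H$. Subtracting \eqref{id3} from \eqref{id2} leaves $S_2=E(u_1,u_2)^*-\bar E(u_1+\rho,u_2+\rho)$. Both operators preserve $\Lambda\otimes\bar\Lambda$.

\emph{Step 2: $\langle S_1F\rangle=\langle S_2F\rangle=0$ for all $F$.} Apply Lemma~\ref{ward} to each term on the left of \eqref{id1}--\eqref{id3}. The terms containing $p_k^*F$ or $\bar p_k^*F$, and the term $\bar L_1F$, produce finitely many brackets $\langle\p(a)F'\rangle_\epsilon$ with $|a|\le|\eta|$. The remaining terms of $\langle S_1F\rangle_\epsilon$ and $\langle S_2F\rangle_\epsilon$ are, respectively,
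\[
\sum_{k\ge1}\big\langle\big(\p(z^k\eta)\bar p_k-\p(\bar z^k\eta)p_k\big)F\big\rangle_\epsilon,\qquad\sum_{k\ge1}\big\langle\big(\p(z^{k-1}\eta)\bar p_k-\p(\bar z^{k+1}\eta)p_k\big)F\big\rangle_\epsilon .
\]
Expand the products with \eqref{rules}. The terms of type $\p$ cancel in the first sum, and telescope to $\p(\bar z\eta)$ in the second. The terms of type $\p_2$ add up to kernels bounded by $2|\eta(z)|/|1-z\bar w|$. Since $\E[A_\epsilon^{-s-1}\m_\epsilon(|\eta|)]\le2R_\epsilon$, the bounds \eqref{bounds} for $\m_\epsilon$ give $|\langle S_iF\rangle_\epsilon|\le C_FR_\epsilon$. Lemma~\ref{error} concludes this step.

\emph{Step 3: solving the identities.} By rotation invariance, $\langle F\bar G\rangle=0$ when $F,G\in\Lambda$ are homogeneous of different degrees. So there is a degree preserving operator $\mathsf D$ on $\Lambda$ with $\langle F\bar G\rangle=(F,\mathsf DG)$. Step 2 says that
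\[
\mathsf H\mathsf D=\mathsf D\mathsf H,\qquad E(u_1,u_2)\,\mathsf D=\mathsf D\,E(u_1+\rho,u_2+\rho).
\]
We have $\mathsf D1=\E[A^{-s}]$. Suppose that $\mathsf DP_\mu=e_\mu P_\mu$. By Lemma~\ref{pieri},
\[
\sum_{\lambda=\mu\cup\square}\psi_{\lambda/\mu}\Big[(u_1+\rho+c_\square)(u_2+\rho+c_\square)\,\mathsf DP_\lambda-e_\mu(u_1+c_\square)(u_2+c_\square)P_\lambda\Big]=0 .
\]
Distinct boxes have distinct contents, because $\beta$ is irrational. Hence the summands lie in distinct eigenspaces of $\mathsf H$, and each of them vanishes. By induction on $|\lambda|$, we get $\mathsf DP_\lambda=\E[A^{-s}]\,d_\lambda(s)P_\lambda$.
\end{proof}

\subsection{The shift equation}

It remains to find the normalization $\E[A^{-s}]$. As in Remy's proof of the Fyodorov--Bouchaud formula \cite{Remy}, we obtain a shift equation from a singularity at the boundary.

\begin{proof}[Proof of Theorem~\ref{th:aux} for irrational $\beta$]
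For $|x|\le1$ let $f_x(z)=(1-xz)^\beta$, and put $f=f_1$. We have $|\arg f_x|\le\pi\beta/2<\pi/2$. So $|m(f_x)|\ge C^{-1}m(|f_x|)\ge C^{-1}m(\Ann)$ for every finite positive measure $m$ on $\D$.

For $k\ge1$, the function $x\mapsto-s\,\E[\m(f_x)^{-s-1}\m(\bar z^kf_x)]$ is holomorphic in $\D$ and continuous on $\overline\D$. By rotation invariance it is a multiple of $x^k$. Since $f_x=\exp(\theta\sum x^nz^n/n)$, the coefficient is $\langle g_k\bar p_k\rangle$. We evaluate it with (J3), Proposition~\ref{orth} and $(g_k,p_k)=1$. Taking $x=1$ and using (c), we obtain
\begin{equation}\label{ak}
I_k:=\int_\D\bar z^kf(z)G(z)\omega(z)\,d^2z=-\frac1s\,d_{(k)}(s)\,\E[A^{-s}],\qquad G(z):=\E\big[\m^z(f)^{-s-1}\big].
\end{equation}

By \eqref{lower}, $G$ is bounded. We claim that
\begin{equation}\label{Glimit}
G(z)\longrightarrow G_1:=\E[A^{-s-1}]\qquad\text{as }z\to1 .
\end{equation}
By Lemma~\ref{whitney}, $\m^z(B_z)\to0$ in probability, and the functions $e^{\Cov(z,\cdot)}\omega$ restricted to $\{|w|\ge1/2\}\setminus B_z$ are uniformly integrable. On $|w|\le1/2$ the kernel converges uniformly. Since $f(w)e^{\Cov(1,w)}=(1-\bar w)^{-\beta}$, it follows that $\m^z(f)\to\m((1-\bar w)^{-\beta})$ in probability. Next, the function $x\mapsto\E[\m((1-x\bar w)^{-\beta})^{-s-1}]$ is holomorphic and rotation invariant in $\D$, so it is constant and equal to $G_1$. We let $x\uparrow1$, using $|1-x\bar w|\ge|1-w|/2$, and \eqref{Glimit} follows by dominated convergence.

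For $k\ge2$, expanding $f$ in a power series gives
\[
J_k:=\int_\D\bar z^kf\,\omega\,d^2z=\frac{\Gamma(k-\beta)}{\Gamma(-\beta)\,k!}\cdot\frac{\pi\Gamma(k+\nu-\beta)\Gamma(1+\beta)}{\Gamma(k+\nu+1)}\sim\frac{\pi\Gamma(1+\beta)}{\Gamma(-\beta)}\,k^{-2\rho}.
\]
On the other hand, $d_{(k)}(s)\sim\frac{\Gamma(u_1+\rho)\Gamma(u_2+\rho)}{\Gamma(u_1)\Gamma(u_2)}k^{-2\rho}$. With \eqref{ak} and \eqref{defN}, we find
\[
\frac{I_k}{J_k}\longrightarrow\ell:=\frac{N(s+1)}{\sigma N(s)}\,\E[A^{-s}].
\]
To see that $\ell=G_1$, write for $0<r<1$
\[
\sum_{k\ge0}\binom{k+4}4r^k\,(I_{k+2}-G_1J_{k+2})=\int_\D\frac{\bar z^2f(z)\,(G(z)-G_1)}{(1-r\bar z)^5}\,\omega(z)\,d^2z .
\]
As $r\uparrow1$, the left-hand side is $(\ell-G_1+o(1))\,c\,(1-r)^{2\beta-3}$ for some $c\ne0$. On the right, $|z|^2\omega$ is integrable, $|f|\omega\le C|1-z|^{2\beta}$ near $1$, and $|1-r\bar z|\ge C^{-1}(1-r+|1-z|)$. By \eqref{Glimit}, the right-hand side is $o((1-r)^{2\beta-3})$. Hence $\ell=G_1$.

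We have shown that $\Delta(s)=\ln\E[(A/\sigma)^{-s}]-\ln N(s)$ has period $1$ on $]0,\infty[$. The first term is convex, and $(\ln N)''(s)\to0$ as $s\to\infty$. So $\Delta$ is convex and periodic, hence constant. It tends to $0$ as $s\to0$. Finally, moments on an interval of orders determine the law of a positive variable.
\end{proof}

\subsection{Removing the harmonic function}

\begin{proof}[Proof of Theorem~\ref{th:general}]
Write $t_n=\sqrt{\beta/n}\,\zeta_n$ and fix $q\in]0,1[$. Let $A_q$ be the variable obtained from $A$ by replacing each $\xi_n$ with
\[
\xi_n^q=q^{n/2}\zeta_n+\sqrt{1-q^n}\;\xi_n .
\]
Define the complex Hermite polynomials, indexed by finitely supported multi-indices $a,b$, by
\begin{equation}\label{hermite}
\exp\sum_n(x_n\xi_n+x_n'\bar\xi_n-x_nx_n')=\sum_{a,b}\frac{x^a\,x'^{\,b}}{a!\,b!}H_{ab}(\xi),
\end{equation}
and put $\|a\|=\sum na_n$. By Mehler's formula, the law of $\xi^q$ has density
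\[
\sum_{a,b}q^{(\|a\|+\|b\|)/2}\,\frac{H_{ab}(\zeta)\,\overline{H_{ab}(\xi)}}{a!\,b!}
\]
with respect to that of $\xi$. The series converges in $L^2$. Indeed, its squared norm is $\prod_n(1-q^{2n})^{-1}\exp\big(\frac{2q^n}{1+q^n}|\zeta_n|^2\big)$, which is finite because $\phi$ is holomorphic in $\D$.

A shift of $\xi_n$ by $\tau_n$ multiplies $\m$ by $\exp\big(\sqrt{\beta/n}\,(\tau_nz^n+\bar\tau_n\bar z^n)\big)$. Taking Taylor coefficients in the Cameron--Martin formula therefore gives
\[
\E\big[A^{-s}\,\overline{H_{ab}(\xi)}\big]=\Big\langle\prod_n\big(\sqrt{\beta/n}\,p_n\big)^{a_n}\big(\sqrt{\beta/n}\,\bar p_n\big)^{b_n}\Big\rangle,
\]
which vanishes unless $\|a\|=\|b\|$. Since $A^{-s}\in L^2$, we may integrate it against the density term by term. With $x_n=\sqrt{\beta/n}\,p_n$, $x_n'=\sqrt{\beta/n}\,\bar p_n$ and $\xi=\zeta$, the series \eqref{hermite} becomes \eqref{defa}. Proposition~\ref{orth} now yields
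\begin{equation}\label{Aq}
\E[A_q^{-s}]=\E[A^{-s}]\sum_{k\ge0}q^k\sum_{|\lambda|=k}a_{\lambda\lambda}(\phi)\,d_\lambda(s).
\end{equation}

We have $A_q=\int|e^{\phi(\sqrt q\,z)+\varphi_q(z)}|^2|z|^{-\alpha\gamma}dM$, where $\varphi_q=\sum\sqrt{\beta(1-q^n)/n}\,\xi_nz^n$. As $q\uparrow1$, the exponent converges to $\phi$ locally uniformly. On $|z|\ge1/2$ the intensity of this measure is at most
\[
C\,|e^{\phi(\sqrt q\,z)}|^2(1-q|z|^2)^{2\beta}.
\]
These functions are uniformly integrable by \eqref{condphi}, so $A_q\to Z(\phi)$ in probability. Moreover $A_q\ge C^{-1}\exp(-2\sum3^{-n}|\xi_n|)\,M(\Ann)$, and this lower bound has all negative moments. Hence $\E[A_q^{-s}]\to\E[Z(\phi)^{-s}]$. We conclude with \eqref{Aq} and Theorem~\ref{th:aux}.
\end{proof}

\subsection{End of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorems~\ref{th:main} and \ref{th:aux}]
Let $\beta$ be irrational and take $\phi=0$ in Theorem~\ref{th:general}. All the $d_\lambda(s)$ are positive, so monotone convergence gives $\E[(Z/\sigma)^{-s}]=N(s)\sum_\lambda d_\lambda(s)$. In particular the sum is finite. By Proposition~\ref{mellin}, the continuous functions $t\mapsto\E[e^{-tZ/\sigma}]$ and $W_{\beta,\nu}$ have the same finite Mellin transform for all $s>0$. They are therefore equal.

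Both are continuous in $\gamma$, so the equality extends to rational $\beta$. Proposition~\ref{mellin} then gives the moment formula for all $\beta$. Theorem~\ref{th:aux} extends to rational $\beta$ because the law of $A$ is continuous in $\gamma$.
\end{proof}

\section{The case $\gamma=2$ and the maximum of the discrete GFF}\label{sec:crit}

At $\gamma=2$ the measure $M$ vanishes. It is replaced by the derivative martingale
\[
M'(dz)=\lim_{\epsilon\to0}\Big(2\ln\frac1\epsilon-X_\epsilon(z)\Big)\epsilon^2e^{2X_\epsilon(z)}\,d^2z .
\]
This is a constant multiple of the measure obtained by the Seneta--Heyde norming, and the white noise and circle average constructions agree; see \cite{DRSV}, \cite[Section~4]{HRV} and \cite{Pow}. Aru, Powell and Sep\'ulveda \cite{APS} proved that $M/(2-\gamma)\to2M'$ in probability as $\gamma\uparrow2$. We only use this against test functions with compact support.

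For $t>0$, let $Y_t$ be the solution of
\[
Y_t''(r)=(1+2\sqrt t\cosh r)\,Y_t(r),\qquad Y_t(r)\sim\sqrt\pi\,t^{-1/8}e^{-r/4}\exp\big(-2t^{1/4}e^{r/2}\big)\quad(r\to+\infty).
\]

\begin{theorem}[Critical total mass]\label{th:crit}
For all $t>0$,
\[
\E\Big[\exp\Big(-\frac{2t}\pi M'(\D)\Big)\Big]=W_{1,2}(t)=-t\,Y_t(0)\,Y_t'(0).
\]
\end{theorem}

\begin{proof}
Take $\alpha=0$, so that $\nu=1+\beta$. As $\sigma\sim\pi(2-\gamma)$, we have $M/\sigma\to\frac2\pi M'$ against compactly supported test functions. We check that no mass escapes to the boundary.

Let $B=B(0,1/2)$ and $\gamma\in[1,2[$. By Theorem~\ref{th:aux}, $\E[(A/\sigma)^{1/2}]$ is bounded in $\gamma$. We have $A\ge e^{-2\sup_B|\varphi|}M(B)$, with independent factors. So $\E[(M(B)/\sigma)^{1/2}]$ is bounded too.

The annulus $\{2^{-n-1}<1-|z|\le2^{-n}\}$ is covered by $C2^n$ sets $\psi(B)$, where $\psi$ is a M\"obius transform of $\D$ with $|\psi'|\le C2^{-n}$ on $B$. The variable $M(\psi(B))$ has the law of $\int_B|\psi'|^{2+2\beta}dM$. By subadditivity of the square root,
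\[
\E\Big[\big(M(1-|z|\le2^{-n})/\sigma\big)^{1/2}\Big]\le C2^{-n\beta},
\]
uniformly in $\gamma\in[1,2[$. Hence $Z/\sigma\to\frac2\pi M'(\D)$ in probability. The first equality follows from Theorem~\ref{th:main} and the continuity of $W$.

For $\beta=1$ and $\nu=2$, the change of variable $r=x+\frac12\ln t$ turns $y_\pm(x)$ into $Y_t(\pm r)$. The Wronskian is then $-2Y_t(0)Y_t'(0)$, which gives the second equality.
\end{proof}

Let $D_N=\{x\in\Z^2:\operatorname{dist}_\infty(x/N,\D^c)>1/N\}$. Let $h^N$ be the centered Gaussian field on $D_N$ whose covariance is the expected number of visits of simple random walk killed on leaving $D_N$. Put
\[
m_N=\sqrt{2/\pi}\,\Big(2\ln N-\frac34\ln\ln N\Big).
\]
Biskup and Louidor \cite{BL}, building on \cite{BDZ}, proved that for every $x\in\R$
\[
\P\Big(\max_{D_N}h^N\le m_N+x\Big)\longrightarrow\E\Big[\exp\big(-c\,e^{-\sqrt{2\pi}\,x}M'(\D)\big)\Big]
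\]
for a constant $c\in]0,\infty[$. Their random intensity is a multiple of the normalized derivative martingale weighted by the squared conformal radius, which is our $M'$. Combining this with Theorem~\ref{th:crit} and with Proposition~\ref{wkb} below gives the following result.

\begin{theorem}[Law of the maximum]\label{th:max}
There is a constant $c_*>0$ such that, for all $x\in\R$,
\[
\lim_{N\to\infty}\P\Big(\max_{D_N}h^N\le m_N+x\Big)=-t\,Y_t(0)\,Y_t'(0),\qquad t=c_*e^{-\sqrt{2\pi}\,x}.
\]
As $x\to-\infty$, this limit is asymptotic to
\[
\pi t\,\exp\Big(-\frac{4\,\Gamma(3/4)^2}{\sqrt\pi}\,t^{1/4}\Big).
\]
\end{theorem}

Ding \cite{Ding} showed, in a box and with unspecified constants, that the lower tail of the maximum is doubly exponential. For the limiting law in the disk, Theorem~\ref{th:max} gives the exact rate $\sqrt{2\pi}/4$.

\section{Questions related to other domains and boundary conditions}

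Theorem~\ref{th:general} is less explicit than Theorem~\ref{th:main}. We do not know whether its series reduces to a differential equation for a domain other than the disk, such as the square.

The Neumann GFF of \cite{HRV} corresponds to replacing $\varphi$ by $2\varphi$ in \eqref{defm}. The laws of $\varphi$ and $2\varphi$ are mutually singular, and we have no closed formula for the law of the bulk mass in that case.

Finally, the variable $x$ in \eqref{ODE} enters our proof only through the computation of Proposition~\ref{mellin}. It would be interesting to find a one-dimensional process, built from the GFF, for which \eqref{mainformula} is a Feynman--Kac formula.

\section{Appendix}

\subsection{Asymptotics of the Laplace transform}

\begin{proposition}\label{wkb}
Let $0<\beta\le1$, $\nu>0$ and $a=1/(2+2\beta)$. As $t\to\infty$,
\[
W_{\beta,\nu}(t)=\frac{2\pi\sqrt\beta\;t^{\nu/(2\beta)}}{\Gamma(1+\nu)\Gamma(\nu/\beta)}\exp\Big(-\frac{\Gamma(-a)\Gamma(a-\frac12)}{2\sqrt\pi\,(1+\beta)}(\beta^2t)^a\Big)\big(1+O(t^{-a})\big).
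\]
\end{proposition}

\begin{proof}
Let $V=e^{-x}+\beta^2te^{\beta x}$ and $j=e^{-x/2}+\beta\sqrt t\,e^{\beta x/2}-\sqrt V$. The function $j$ is integrable. A translation in $x$ and the substitution $v=e^{(1+\beta)x}$ give
\[
I:=\int_\R j\,dx=\frac{(\beta^2t)^a}{1+\beta}\int_0^\infty\frac{1+\sqrt v-\sqrt{1+v}}{v^{a+1}}\,dv=\frac{\Gamma(-a)\Gamma(a-\frac12)}{2\sqrt\pi\,(1+\beta)}(\beta^2t)^a .
\]
The function $\Xi(x)=-2e^{-x/2}+2\sqrt t\,e^{\beta x/2}-\int_{-\infty}^xj$ is a primitive of $\sqrt V$. Since $|V'|,|V''|\le V$,
\[
\mathcal V:=\int_\R\Big|V^{-1/4}(V^{-1/4})''-\frac{\nu^2}4V^{-1/2}\Big|\,dx\le C\int_\R V^{-1/2}\,dx=O(t^{-a}).
\]
The Liouville--Green theorem \cite[Chapter~6, Theorem~2.1]{Olv} provides solutions $V^{-1/4}e^{\mp\Xi}(1+\varepsilon_\pm)$ of \eqref{ODE}, with $\varepsilon_\pm\to0$ at $\pm\infty$, and with $|\varepsilon_\pm|$ and $\frac12V^{-1/2}|\varepsilon_\pm'|$ at most $e^{\mathcal V/2}-1$. Comparing asymptotics, we get
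\[
y_-=\sqrt\pi\,V^{-1/4}e^{\Xi}(1+\varepsilon_-),\qquad y_+=\sqrt{\pi\beta}\,V^{-1/4}e^{-\Xi-I}(1+\varepsilon_+).
\]
Their Wronskian is $2\pi\sqrt\beta\,e^{-I}(1+O(t^{-a}))$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ARS} M. Ang, G. Remy, X. Sun, FZZ formula of boundary Liouville CFT via conformal welding, arXiv:2104.09478.
\bibitem{ARSZ} M. Ang, G. Remy, X. Sun, T. Zhu, Derivation of all structure constants for boundary Liouville CFT, arXiv:2305.18266.
\bibitem{APS} J. Aru, E. Powell, A. Sep\'ulveda, Critical Liouville measure as a limit of subcritical measures, \emph{Electron. Commun. Probab.} 24 (2019).
\bibitem{AMOS} H. Awata, Y. Matsuo, S. Odake, J. Shiraishi, Collective field theory, Calogero--Sutherland model and generalized matrix models, \emph{Phys. Lett. B} 347 (1995).
\bibitem{BLZ} V. Bazhanov, S. Lukyanov, A. Zamolodchikov, Spectral determinants for Schr\"odinger equation and Q-operators of conformal field theory, \emph{J. Stat. Phys.} 102 (2001).
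\bibitem{BL} M. Biskup, O. Louidor, Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field, \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{BCT} E. Braaten, T. Curtright, C. Thorn, Quantum B\"acklund transformation for the Liouville theory, \emph{Phys. Lett. B} 118 (1982).
\bibitem{BDZ} M. Bramson, J. Ding, O. Zeitouni, Convergence in law of the maximum of the two-dimensional discrete Gaussian free field, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{CL} X. Cao, P. Le Doussal, Joint min-max distribution and Edwards--Anderson's order parameter of the circular $1/f$-noise model, \emph{Europhys. Lett.} 114 (2016).
\bibitem{CN} R. Chhaibi, J. Najnudel, On the circle, $GMC^\gamma=\varprojlim C\beta E_n$ for $\gamma=\sqrt{2/\beta}$, $(\gamma\le1)$, arXiv:1904.00578.
\bibitem{DKRV} F. David, A. Kupiainen, R. Rhodes, V. Vargas, Liouville quantum gravity on the Riemann sphere, \emph{Comm. Math. Phys.} 342 (2016).
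\bibitem{Ding} J. Ding, Exponential and double exponential tails for maximum of two-dimensional discrete Gaussian free field, \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{DT} P. Dorey, R. Tateo, Anharmonic oscillators, the thermodynamic Bethe ansatz and nonlinear integral equations, \emph{J. Phys. A} 32 (1999).
\bibitem{Duf} D. Dufresne, The distribution of a perpetuity, with applications to risk theory and pension funding, \emph{Scand. Actuar. J.} (1990).
\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, Renormalization of critical Gaussian multiplicative chaos and KPZ relation, \emph{Comm. Math. Phys.} 330 (2014).
\bibitem{DS} B. Duplantier, S. Sheffield, Liouville quantum gravity and KPZ, \emph{Invent. Math.} 185 (2011).
\bibitem{FR} V. Fateev, S. Ribault, Conformal Toda theory with a boundary, \emph{J. High Energy Phys.} (2010).
\bibitem{FLS} P. Fendley, F. Lesage, H. Saleur, Solving 1D plasmas and 2D boundary problems using Jack polynomials and functional relations, \emph{J. Stat. Phys.} 79 (1995).
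\bibitem{FB} Y. Fyodorov, J.-P. Bouchaud, Freezing and extreme-value statistics in a random energy model with logarithmically correlated potential, \emph{J. Phys. A} 41 (2008).
\bibitem{FLR} Y. Fyodorov, P. Le Doussal, A. Rosso, Statistical mechanics of logarithmic REM: duality, freezing and extreme value statistics of $1/f$ noises generated by Gaussian free fields, \emph{J. Stat. Mech.} (2009).
\bibitem{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, Conformal bootstrap in Liouville theory, \emph{Acta Math.} 233 (2024).
\bibitem{GRW} C. Guillarmou, R. Rhodes, B. Wu, Conformal bootstrap for surfaces with boundary in Liouville CFT. Part II: spectral resolution and bootstrap, arXiv:2610.03539.
\bibitem{HRV} Y. Huang, R. Rhodes, V. Vargas, Liouville quantum gravity on the unit disk, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).
\bibitem{JSW} J. Junnila, E. Saksman, C. Webb, Decompositions of log-correlated fields with applications, \emph{Ann. Appl. Probab.} 29 (2019).
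\bibitem{Kah} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem{KRV} A. Kupiainen, R. Rhodes, V. Vargas, Integrability of Liouville theory: proof of the DOZZ formula, \emph{Ann. of Math.} 191 (2020).
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{Olv} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{Ost} D. Ostrovsky, Mellin transform of the limit lognormal distribution, \emph{Comm. Math. Phys.} 288 (2009).
\bibitem{Pow} E. Powell, Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{Remy} G. Remy, The Fyodorov--Bouchaud formula and Liouville conformal field theory, \emph{Duke Math. J.} 169 (2020).
\bibitem{RZ} G. Remy, T. Zhu, The distribution of Gaussian multiplicative chaos on the unit interval, \emph{Ann. Probab.} 48 (2020).
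\bibitem{RV} R. Rhodes, V. Vargas, Gaussian multiplicative chaos and applications: a review, \emph{Probab. Surv.} 11 (2014).
\bibitem{RVtail} R. Rhodes, V. Vargas, The tail expansion of Gaussian multiplicative chaos and the Liouville reflection coefficient, \emph{Ann. Probab.} 47 (2019).
\bibitem{Sta} R. Stanley, Some combinatorial properties of Jack symmetric functions, \emph{Adv. Math.} 77 (1989).
\bibitem{Wong} M. D. Wong, Universal tail profile of Gaussian multiplicative chaos, \emph{Probab. Theory Related Fields} 177 (2020).
\bibitem{Zam} Al. Zamolodchikov, Generalized Mathieu equation and Liouville TBA, in \emph{Quantum Field Theories in Two Dimensions}, vol.~2, World Scientific, 2012.
\end{thebibliography}

\end{document}
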